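\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{\textbf{Non-differentiable minimizers for the vectorial Born--Infeld and elastic--plastic functionals}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study maps $u:\Omega\subset\R^n\to\R^2$ that minimize
\[
\int_\Omega\Big(1-\sqrt{1-|Du|^2}-f\cdot u\Big)dx\qquad\text{subject to } |Du|\le1 .
\]
For scalar functions, smooth forces and strictly admissible boundary data, the minimizer is smooth by a theorem of Bartnik and Simon. Since the Lagrangian depends only on $|Du|$, Uhlenbeck's theorem leads one to expect the same for maps. We prove that this is false. In every dimension $n\ge6$ there are such data for which the minimizer is not differentiable at an interior point, near which $f$ vanishes. For large $n$ this happens with zero boundary values on a smooth domain. The same conclusions hold for the Dirichlet energy under the constraint $|Du|\le1$.
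\end{abstract}

\tableofcontents

\section{Introduction}

Minimizers of convex variational integrals for vector-valued maps are in general singular. The main exception is given by Lagrangians that depend only on the length of the gradient, for which the scalar regularity theory survives under very weak growth assumptions. In this paper we ask whether it still survives when the Lagrangian is defined only for $|Du|\le1$. Such a bound describes the maximal field strength in Born--Infeld's theory \cite{BI}, the yield condition in plasticity, and the maximal strain in strain-limiting elasticity \cite{BMRS}.

Let $\Omega\subset\R^n$ be a bounded domain, let $f\in L^\infty(\Omega;\R^N)$, and let $g:\overline\Omega\to\R^N$ be Lipschitz with $|Dg|\le1$. Matrices are measured in the Hilbert--Schmidt norm. We minimize
\[
I_f(u)\doteq\int_\Omega\big(F(Du)-f\cdot u\big)dx
\]
in the class $\mathcal K_g$ of maps $u\in W^{1,\infty}(\Omega;\R^N)\cap C(\overline\Omega;\R^N)$ with $|Du|\le1$ and $u=g$ on $\partial\Omega$. The Lagrangian is either the Born--Infeld or the elastic--plastic one:
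\[
\text{(BI)}\quad F(Z)=1-\sqrt{1-|Z|^2},\qquad\qquad\text{(EP)}\quad F(Z)=\tfrac12|Z|^2 .
\]
By strict convexity there is exactly one minimizer. We call $g$ \emph{strictly admissible} if $\|Dg\|_\infty<1$. The Euler--Lagrange system is formally
\begin{equation}\label{EL}
-\diver(\lambda Du)=f,
\end{equation}
where the pair $(u,\lambda)$ is \emph{compatible}. By this we mean that, almost everywhere,
\begin{itemize}
\item[-] $|Du|<1$ and $\lambda=(1-|Du|^2)^{-1/2}$, in case (BI);
\item[-] $|Du|\le1$, $\lambda\ge1$ and $(\lambda-1)(1-|Du|)=0$, in case (EP).
\end{itemize}
A compatible pair is a \emph{weak solution} if $\lambda\in L^1_{\rm loc}$ and \eqref{EL} holds in the sense of distributions.

The problem we address is whether, for smooth $f$ and strictly admissible $g$, the minimizer belongs to $C^1(\Omega)$. We shall see that the answer is negative for both Lagrangians, already when $N=2$.

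\medskip
\noindent\textbf{Notation and agreements.} We identify $\R^2$ with $\C$, and denote by $a\cdot b$ the real scalar product. Points of $\R^n$ are written $x=(y,z)\in\C\times\R^m$, with $m=n-2$, $y=re^{i\omega}$ and $s=|z|$. We set $\Pi\doteq\{z=0\}$. A smooth function is \emph{flat} on a set if it vanishes there with all of its derivatives. Constants $C$ may change from line to line.

\subsection{Known results}

For $N=1$ the answer is positive. In case (BI), Bartnik and Simon \cite{BS} proved that the minimizer is smooth, with $|Du|<1$, whenever $f$ is smooth and bounded and $g$ is strictly admissible. No assumption on $\partial\Omega$ is needed. Entire minimizers with $f=0$ are affine, see \cite{CY,Ecker}. Unbounded forces are studied in \cite{BIMM,DM}, and \cite{BIMM} contains solutions with $f\in L^q$, $q<n-1$, for which $|Du|=1$ on an interior segment. In case (EP), $W^{2,p}$ regularity for zero boundary data goes back to Brezis and Stampacchia \cite{BrSt} and Gerhardt \cite{Ger}, and $C^{1,1}$ regularity for the torsion problem to Caffarelli and Rivi\`ere \cite{CR}.

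For $N\ge2$, singular minimizers of smooth convex functionals were found by Ne\v cas \cite{Nec}, \v Sver\'ak and Yan \cite{SY}, and Mooney and Savin \cite{MS}. In these examples the Lagrangian is not a function of $|Du|$ alone. When it is, $C^{1,\alpha}$ regularity was proved by Uhlenbeck \cite{Uhl} for power growth. Her theorem was extended by Marcellini \cite{Mar} and by Marcellini and Papi \cite{MP} to much faster growths, exponential ones included. These results concern Lagrangians that are finite everywhere.

Little is known for maps under a gradient constraint. In case (BI), system \eqref{EL} can be written as
\[
-\diver\Sigma=f,\qquad Du=\frac{\Sigma}{\sqrt{1+|\Sigma|^2}},
\]
which is a prototype of the strain-limiting systems of Beck, Bul\'\i\v cek, M\'alek and S\"uli \cite{BBMS}. They prove the existence of a solution with integrable stress $\Sigma$ for strictly admissible Dirichlet data. Systems with gradient constraints were also studied by Rozhkovskaya \cite{Roz}. Safdari \cite{Saf} obtained interior $C^{1,1}$ regularity for a constant force, zero boundary data and a constraint on the operator norm, a case that reduces to a scalar problem. To the best of our knowledge, the continuity of $Du$ in arbitrary dimension has remained open for both Lagrangians.

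\begin{remark}\label{rem_planar}
The question is meaningful only for strictly admissible data. The planar map $u=y^2/(\sqrt5\,|y|)$, which appears in a related context in \cite[Example 3.1]{SS}, satisfies $|Du|=1$ and $\diver(|y|^3Du)=0$. Hence every $\tilde u\in\mathcal K_u$ obeys
\[
\int_\Omega|y|^3|D\tilde u-Du|^2=\int_\Omega|y|^3\big(|D\tilde u|^2-1\big)\le0 .
\]
Thus $u$ minimizes merely because it has no competitors.
\end{remark}

\subsection{Our contributions}

Each of the following theorems holds both for (BI) and for (EP). The first one provides the model singularity.

\begin{theorem}\label{teo_entire}
Let $k\in\{2,3\}$ and $n\ge k^2+2$. There exists a weak solution $(u^*,\lambda^*)$ of \eqref{EL} on $\R^n$, with $f=0$, such that $u^*:\R^n\to\R^2$ is positively homogeneous of degree one and
\[
u^*(y,0)=\frac1{\sqrt{k^2+1}}\,\frac{y^k}{|y|^{k-1}} .
\]
In particular, $u^*$ is not differentiable at the origin. In case {\rm(BI)}, $u^*$ is real analytic and $|Du^*|<1$ outside of the plane $\Pi$.
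\end{theorem}

Our main results show that this singularity is produced by regular, strictly admissible data.

\begin{theorem}\label{teo_six}
Let $n\ge6$. There exist a smooth bounded convex domain $\Omega\subset\R^n$ containing the origin, a force $f\in C^\infty(\overline\Omega;\R^2)$ vanishing near the origin, and $g\in C^4(\overline\Omega;\R^2)$ with $\|Dg\|_\infty<1$, such that the minimizer of $I_f$ in $\mathcal K_g$ is not differentiable at the origin.
\end{theorem}

\begin{theorem}\label{teo_zero}
There exists $n_0$ with the following property. For each $n\ge n_0$ there are a smooth bounded domain $\Omega\subset\R^n$, diffeomorphic to a ball and containing the origin, and $f\in C^\infty(\overline\Omega;\R^2)$ vanishing near the origin, such that the minimizer of $I_f$ with zero boundary values is not differentiable at the origin.
\end{theorem}

In both theorems the minimizer is a weak solution of \eqref{EL}, and it coincides with $u^*$ near the origin. Adding zero components gives examples for every $N\ge2$.

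The proof consists of three steps.
\begin{itemize}
\item[$(\mathscr P1)$] Proposition \ref{prop_core} (\textbf{the homogeneous solution}). The weight $|y|^3$ in Remark \ref{rem_planar} violates the condition $\lambda\ge1$. The weight $(|y|/|z|)^3$ solves the same equation, is large near $\Pi$, and is locally integrable when $n\ge6$. We find an exact solution with this behavior near $\Pi$ that is regular near $\{y=0,\ z\ne0\}$.
\item[$(\mathscr P2)$] Proposition \ref{prop_ext} (\textbf{changing the trace on $\Pi$}). By Remark \ref{rem_planar} applied on $\Pi$, the boundary values of $u^*$ are never strictly admissible. A direct cut-off would give an unbounded force, since $\lambda^*$ blows up on $\Pi$. Instead, we prescribe a new trace on $\Pi$ and solve \eqref{EL} to infinite order there. The only obstruction is the blow-up of a Riccati equation, whose quadratic term is $O(1/n)$.
\item[$(\mathscr P3)$] Lemma \ref{lem_off} and Proposition \ref{prop_cut} (\textbf{cutting off}). We cut off in the variable $z$, keeping the constraint and the smoothness of the force.
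\end{itemize}
Cutting off a function whose gradient saturates the constraint on a subspace, and reading the force from the equation, is also the way the scalar examples of Byeon, Ikoma, Malchiodi and Mari \cite{BIMM} are built. We check the equation across $\Pi$ by excising a tubular neighborhood, as they do.

\subsection{Open problems and outline of the paper}

We have not computed $n_0$, and the construction gives no information in low dimensions.

\begin{question}
Let $n\le5$. Is the minimizer of class $C^1$ for smooth $f$ and strictly admissible $g$?
\end{question}

\begin{question}
Can the domain in Theorem \ref{teo_zero} be chosen convex?
\end{question}

Section \ref{sec_prelim} describes our symmetry reduction and a criterion for minimality. The three steps above are carried out in Section \ref{sec_tools}, and the theorems are deduced in Section \ref{sec_proofs}.

\section{Preliminaries}\label{sec_prelim}

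Hereafter $k\in\{2,3\}$ and $n\ge k^2+2$. We set
\[
L\doteq\sqrt{k^2+1},\qquad\alpha\doteq k^2-1,\qquad d\doteq m-\alpha\ge1 .
\]
We consider pairs of the form
\begin{equation}\label{ansatz}
u=L^{-1}\zeta(r,s)\,e^{ik\omega},\qquad\lambda=\lambda(r,s),
\end{equation}
with $\zeta$ complex valued, and use $(u,\lambda)$ and $(\zeta,\lambda)$ interchangeably. Writing $\nabla=(\partial_r,\partial_s)$, we have
\begin{align}
L^2|Du|^2&=H[\zeta]\doteq|\zeta_r|^2+|\zeta_s|^2+\frac{k^2}{r^2}|\zeta|^2,\label{defH}\\
L\diver(\lambda Du)&=\big(\lambda\,\cD\zeta+\lambda_r\zeta_r+\lambda_s\zeta_s\big)e^{ik\omega},\label{reduced}
\end{align}
where
\[
\cL\doteq\partial_r^2+\frac1r\partial_r-\frac{k^2}{r^2},\qquad\cD\doteq\cL+\partial_s^2+\frac{m-1}s\partial_s .
\]
To treat the two Lagrangians together, let $\iota=1$ in case (BI) and $\iota=0$ in case (EP). At points where $\lambda>1$, compatibility then reads
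\begin{equation}\label{constraint}
H[\zeta]=L^2\big(1-\iota\lambda^{-2}\big).
\end{equation}
We fix an even function $\eta\in C^\infty(\R)$, non-increasing on $[0,\infty)$, with $\eta=1$ on $[0,\frac14]$ and $\eta=0$ on $[\frac12,\infty)$.

\begin{lemma}\label{lem_min}
Let $\Omega$ be a bounded domain, $f\in L^\infty(\Omega;\R^2)$, and let $(u,\lambda)$ be compatible, with $u$ Lipschitz on $\overline\Omega$. Assume that \eqref{EL} holds in the sense of distributions on $\Omega\setminus\Pi$, and that
\begin{equation}\label{bounds}
\lambda\le Cs^{-\alpha},\qquad\lambda|D_zu|\le Cs^{1-\alpha}\qquad\text{on }\Omega\setminus\Pi .
\end{equation}
Then $(u,\lambda)$ is a weak solution on $\Omega$, and $u$ minimizes $I_f$ in $\mathcal K_u$.
\end{lemma}

\begin{proof}
Since $m>\alpha$, we have $\lambda\in L^1(\Omega)$. Given $\Phi\in C^\infty_c(\Omega;\R^2)$, test the equation with $(1-\eta(s/\delta))\Phi$. The term containing $\eta'$ is bounded by
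\[
C\delta^{-1}\int_{\Omega\cap\{s<\delta\}}s^{1-\alpha}\,dx\le C\delta^{d}.
\]
Letting $\delta\to0$, we obtain \eqref{EL} on $\Omega$.

If $\tilde u\in\mathcal K_u$, then $\tilde u-u$ is a uniform limit of test maps whose gradients are uniformly bounded and converge a.e. Therefore
\[
\int_\Omega\lambda Du\cdot(D\tilde u-Du)=\int_\Omega f\cdot(\tilde u-u).
\]
It remains to observe that $F(Z)\ge F(Du)+\lambda Du\cdot(Z-Du)$ for $|Z|\le1$. In case (BI) this is the convexity of $F$. In case (EP) it follows from convexity and from $(\lambda-1)Du\cdot(Z-Du)\le0$.
\end{proof}

We shall also use the classical theorem of Briot and Bouquet, see \cite[Chapter 4]{IKSY}. \emph{If $G$ is analytic near $(0,Y_0)$, $G(0,Y_0)=0$ and no eigenvalue of $D_YG(0,Y_0)$ is a positive integer, then the system $\xi Y_\xi=G(\xi,Y)$ has a unique analytic solution near $\xi=0$ with $Y(0)=Y_0$.}

\section{Main tools}\label{sec_tools}

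\subsection{The homogeneous solution}

\begin{proposition}\label{prop_core}
There exist $T>0$ and positive functions $v\in C^1(0,\infty)$, $\lambda^*\in C(0,\infty)$ of the variable $t=s/r$ such that, with $\zeta^*\doteq r\,v(t)$ and $u^*$ given by \eqref{ansatz}, the following hold.
\begin{itemize}
\item[\rm(a)] The pair $(u^*,\lambda^*)$ is compatible, and $\diver(\lambda^*Du^*)=0$ on $\R^n\setminus\Pi$. It is real analytic there, except on the cone $\Gamma\doteq\{s=Tr\}$ in case {\rm(EP)}.
\item[\rm(b)] Near $t=0$ we have $\lambda^*=t^{-\alpha}e^{\varphi(t)}$. The functions $v$ and $\varphi$ extend analytically across $t=0$, with $v=1+O(t^{\alpha+2})$ and $\varphi'(0)=0$. They are even if $k=3$.
\item[\rm(c)] In case {\rm(EP)}, $\lambda^*=1$ on $[T,\infty)$, and the restrictions of $v$ and $\lambda^*$ to $(0,T]$ have negative derivatives. The restrictions of $v$ and $\lambda^*$ to either side of $T$ extend analytically across $T$.
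\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1:} \textsl{reduction to a first order system.}

For positive functions $v(t)$ and $\lambda(t)$, define $c$, $w$ and $P$ by
\begin{equation}\label{eq_v}
c\doteq\frac{t^2}{1+t^2},\qquad tv'=-cwv,\qquad t\lambda'=-P\lambda .
\end{equation}
For $\zeta=rv(t)$ we have $\zeta_r=v-tv'$ and $\zeta_s=v'$. Hence
\begin{equation}\label{eq_Hw}
H=v^2\big[L^2+cw(w+2)\big],\qquad\nabla t\cdot\nabla\zeta=-\frac{tv(1+w)}r,
\end{equation}
and
\[
r\,\cD\zeta=(1+t^2)v''+\Big(\frac{m-1}t-t\Big)v'-\alpha v .
\]
Differentiating $tvw=-(1+t^2)v'$ gives $tw'=-w+cw(w+2)-(1+t^2)v''/v$. By \eqref{reduced}, the equation $\diver(\lambda Du)=0$ is therefore equivalent to
\begin{equation}\label{eq_w}
tw'=(1+w)^2-k^2-(1-c)\,w\,(w+m+2)+(1+w)P .
\end{equation}
Set
\[
M\doteq\alpha-cw+(m-1)(1-c)w+\frac{k^2w}{1+w}.
\]
Since $k^2>L$, we have $\alpha\le M\le C$ for $0\le w\le L-1$. Equation \eqref{eq_w} can be rewritten as
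\begin{equation}\label{eq_w2}
tw'=w\Big[\frac{k^2}{1+w}-1+c(w+2)\Big]-\big[M-(1+w)P\big].
\end{equation}
Together with \eqref{eq_Hw} and $tc'=2c(1-c)$, it implies
\begin{equation}\label{eq_Hprime}
tH'=-2cv^2(1+w)\big[M-(1+w)P\big].
\end{equation}

We close the system for $(v,w)$ by choosing
\begin{equation}\label{eq_P}
P=\frac{(1+w)M}{(1+w)^2+\nu},\qquad\nu\doteq\iota\,\frac{L^2-H}{cv^2},
\end{equation}
so that $M-(1+w)P=\nu P/(1+w)$. In case (BI), \eqref{eq_Hprime} becomes $tH'=-2(L^2-H)P$. Thus $\lambda=(1-H/L^2)^{-1/2}$ does satisfy $t\lambda'=-P\lambda$. In case (EP), \eqref{eq_Hprime} says that $H$ is constant. In this case we use \eqref{eq_P} only for $t\le T$, and take $P=0$, $\lambda=1$ for $t>T$.

\medskip
\noindent\textbf{Step 2:} \textsl{solutions for large $t$.}

Put $\xi=t^{-2}$ and $v=t^{1-k}q$, so that $c=(1+\xi)^{-1}$ and $v^2=\xi^{k-1}q^2$. For each $A>0$, the function $P$ is analytic in $(\xi,q,w)$ near $(0,A,k-1)$ and vanishes at $\xi=0$. The system takes the form
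\[
2\xi q_\xi=q\,(w-k+1)+O(\xi),\qquad2\xi w_\xi=k^2-(1+w)^2+O(\xi),
\]
with analytic remainders. After division by $2$, the linearization at $(A,k-1)$ has eigenvalues $0$ and $-k$. By the theorem of Briot and Bouquet, there is an analytic solution with $(q,w)=(A,k-1)$ at $\xi=0$. The corresponding map
\[
u=L^{-1}y^ks^{1-k}q(r^2/s^2)
\]
is analytic near $\{y=0,\ z\ne0\}$, and $Du=0$ on this set.

In case (EP), $q$ is proportional to $A$ and $w$ does not depend on $A$. Moreover, $H=\xi^{k-1}q^2[L^2+cw(w+2)]$ is increasing for small $\xi$. We fix $T$ so large that $H$ decreases in $t$ and $0<w<L-1$ on $[T,\infty)$. Then we choose $A$ so that $H(T)=L^2$.

In case (BI), fix $T$ with $T^2\ge L(L+m+1)$ and continue the solution towards smaller $t$. At $w=0$ we have $tw'=P-\alpha<0$. At $w=L-1$ and for $t\ge T$, equation \eqref{eq_w} gives $tw'>0$. Hence $w$ stays in $(0,L-1)$ and $0<P\le C$. It follows that $\lambda$ stays finite, that $H<L^2$, and that the solution exists on $[T,\infty)$. By \eqref{eq_w}, the function $\mathcal F\doteq t^{k-1}\lambda v\,(1+w+k)$ satisfies
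\[
\frac{t\mathcal F'}{\mathcal F}=k-1-P-cw+\frac{tw'}{1+w+k}\le(1-c)w\le\frac L{t^2},\qquad\mathcal F(\infty)=2kA .
\]
Since $v<1$, we infer that $\lambda(T)\to\infty$ as $A\to\infty$. Also $v^2\ge H/(2L^2)$ by \eqref{eq_Hw}, so $\nu(T)\to0$ as $A\to\infty$.

\medskip
\noindent\textbf{Step 3:} \textsl{behavior as $t\to0$.}

In both cases we continue $(v,w)$ to $t\le T$ by means of \eqref{eq_P}. We have
\begin{equation}\label{eq_nu}
t\nu'=2\nu\,(P-1+c+cw).
\end{equation}
For $0\le w\le L-1$ it holds $P\ge\alpha/(L+\nu)$. Notice that $\alpha/L\ge3/\sqrt5>\frac54$ and $k^2/L-1\ge4/\sqrt5-1>\frac34$. By \eqref{eq_w2} and \eqref{eq_nu}, there is $\nu_0>0$ independent of $A$ such that
\[
t\nu'\ge\tfrac12\nu,\qquad tw'\ge\tfrac34w-C\nu\qquad\text{if }0\le w\le L-1,\ \ 0\le\nu\le\nu_0,
\]
and $C\nu_0<\frac34(L-1)$. In case (BI), we fix $A$ so large that $\nu(T)<\nu_0$. In case (EP), $\nu\equiv0$ and $w\equiv0$ is a solution, so our $w$ cannot reach zero. In both cases the conditions $0<w<L-1$ and $\nu<\nu_0$ persist as $t$ decreases. The solution thus exists on $(0,T]$, with $P>0$ and $\nu+w=O(t^{1/2})$.

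Consequently $P=\alpha+O(t^{1/2})$, and \eqref{eq_nu} gives $\nu=O(t^{2\alpha-2})$. Then
\[
tw'=\big(\alpha+O(t^{1/2})\big)w+O(t^{2\alpha-2}),
\]
and $w=O(t^\alpha)$ because $2\alpha-2>\alpha$. The bounded functions $\tilde w=t^{-\alpha}w$ and $\tilde\nu=t^{2-2\alpha}\nu$ solve
\[
t\tilde w'=\tilde w\Big[c(w+2)-\frac{k^2w}{1+w}\Big]-\frac{t^{\alpha-2}\,\tilde\nu P}{1+w},\qquad
t\tilde\nu'=2\tilde\nu\,(P-\alpha+c+cw).
\]
The right-hand sides are analytic in $(t,\tilde w,\tilde\nu)$ near $t=0$, and vanish at $t=0$. If $k=3$, they are even in $t$. Dividing by $t$, we get a regular analytic system. Hence $\tilde w$ and $\tilde\nu$ extend analytically across $t=0$, and are even if $k=3$.

By \eqref{eq_v}, $v'=O(t^{\alpha+1})$ and $t\varphi'=\alpha-P=O(t^\alpha)$, where $\varphi=\log(t^\alpha\lambda)$. Since $H\to L^2$ as $t\to0$, \eqref{eq_Hw} gives $v(0)=1$. This proves (b). Properties (a) and (c) hold by construction. In case (EP) the equation holds across $\Gamma$ because $v$, $w$ and $\lambda$, hence also $\lambda Du$, are continuous there.
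\end{proof}

\subsection{Changing the trace on the singular plane}

Fix a smooth curve $\mathbf c:[0,\infty)\to\C$, parametrized by arclength, such that
\begin{itemize}
\item[-] $\mathbf c(\ell)=\ell$ on $[0,1]$, but on no larger interval;
\item[-] $\mathbf c(\ell)=(\ell_*-\ell)\,\mathbf e$ near some $\ell_*>1$, for a unit vector $\mathbf e$.
\end{itemize}
In words, the curve makes a loop and returns to the origin along a straight line. Define $\ell(r)$ and $\zeta_0(r)$ by
\[
\ell'=\sqrt{L^2-k^2|\mathbf c(\ell)|^2/r^2},\qquad\ell(r)=r\ \text{ on }(0,1],\qquad\zeta_0\doteq\mathbf c\circ\ell .
\]
Wherever $|\zeta_0|>r$ we would have $\ell'<1$, so that $|\zeta_0|-r$ would be decreasing. Hence $|\zeta_0|\le r$ and $1\le\ell'\le L$, and $\zeta_0$ is smooth on $(0,\infty)$. It does not depend on $n$, and
\begin{equation}\label{profile}
|\zeta_0'|^2+\frac{k^2}{r^2}|\zeta_0|^2=L^2,\qquad|\zeta_0'|\ge1,\qquad\zeta_0(r)=r\ \text{ on }(0,1].
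\end{equation}
For a function $Y(r)$ with values in $\C$, let
\[
B(Y)\doteq\zeta_0'\cdot Y'+\frac{k^2}{r^2}\,\zeta_0\cdot Y .
\]
We consider the Riccati equation
\begin{equation}\label{riccati}
|\zeta_0'|^2p'+B(\zeta_0')\,p+B(\cL\zeta_0)=\frac1d\,\big|\cL\zeta_0+p\,\zeta_0'\big|^2,\qquad p(1)=\alpha .
\end{equation}
On $(0,1]$ its solution is $p=\alpha/r$.

\begin{proposition}\label{prop_ext}
Assume that the solution of \eqref{riccati} exists on $(0,R']$, for some $R'>1$. Then there exist $\eps_0>0$ and a compatible pair $(\zeta,\lambda)$ on $\{r\le R',\ s<\eps_0\}$ with the following properties.
\begin{itemize}
\item[\rm(a)] $(\zeta,\lambda)=(\zeta^*,\lambda^*)$ for $r\le\frac23$.
\item[\rm(b)] For $r\ge\frac12$ we have $\lambda=s^{-\alpha}e^\psi>1$, and $\zeta,\psi$ extend smoothly to $[\frac12,R']\times[-\eps_0,\eps_0]$. At $s=0$ it holds $\zeta=\zeta_0$ and $\partial_s\zeta=\partial_s^3\zeta=0$. If $k=3$, then $\zeta$ is even in $s$.
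\item[\rm(c)] The map $\diver(\lambda Du)$, defined for $s>0$, extends smoothly across $\Pi$.
\item[\rm(d)] If $\zeta_0\in\R\mathbf e$ on an open interval $J\subset(1,R')$, then $\zeta(r,s)\in\R\mathbf e$ for $r\in J$.
\end{itemize}
\end{proposition}

\begin{proof}
With $\lambda=s^{-\alpha}e^\psi$, the equation $\diver(\lambda Du)=0$ and \eqref{constraint} become
\begin{align}
&\zeta_{ss}+\frac{d-1}s\zeta_s+\cL\zeta+\psi_r\zeta_r+\psi_s\zeta_s=0,\label{E}\\
&H[\zeta]=L^2\big(1-\iota\,s^{2\alpha}e^{-2\psi}\big).\label{C}
\end{align}
Near $s=0$, they are solved by $\zeta^*$ and $\psi^*\doteq\alpha\log r+\varphi(s/r)$.

\medskip
\noindent\textbf{Step 1:} \textsl{a formal solution.}

We look for formal series $\zeta=\sum\zeta_j(r)s^j$ and $\psi=\sum\psi_j(r)s^j$ on $(0,R']$, with $\zeta_0$ as above and $\zeta_1=0$. We require that on $(0,1]$ they be the Taylor series of $\zeta^*$ and $\psi^*$. By \eqref{profile}, equation \eqref{C} holds at orders $s^0$ and $s^1$. For $j\ge0$, the coefficient of $s^j$ in \eqref{E} gives
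\begin{equation}\label{Ej}
(j+2)(j+d)\,\zeta_{j+2}=-\cL\zeta_j-\sum_{i=0}^j\psi_i'\,\zeta_{j-i}'-\sum_{i=1}^ji\,(j+2-i)\,\psi_i\,\zeta_{j+2-i}.
\end{equation}
The coefficient of $s^{j+2}$ in \eqref{C} gives
\begin{equation}\label{Cj}
\sum_{i+l=j+2}\Big(\zeta_i'\cdot\zeta_l'+\frac{k^2}{r^2}\zeta_i\cdot\zeta_l\Big)+\sum_{\substack{i+l=j+4\\ i,l\ge2}}i\,l\,\zeta_i\cdot\zeta_l=Q_j,
\end{equation}
where $Q_j$ is the coefficient of $s^{j+2}$ in $-\iota L^2s^{2\alpha}e^{-2\psi}$. Since $2\alpha>2$, it involves only the $\psi_i$ with $i<j$, and $Q_0=0$. We solve these equations for $(\psi_j,\zeta_{j+2})$ by induction on $j$.

For $j=0$, put $Y=\cL\zeta_0+\psi_0'\zeta_0'$. The equations read $\zeta_2=-Y/(2d)$ and $2B(\zeta_2)+4|\zeta_2|^2=0$, that is, $B(Y)=|Y|^2/d$. This is \eqref{riccati} for $p=\psi_0'$, so it determines $\psi_0$ and $\zeta_2$ on $(0,R']$.

For $j\ge1$ the equations have the form
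\[
\zeta_{j+2}=-\frac{\psi_j'\,\zeta_0'+2j\,\psi_j\,\zeta_2}{(j+2)(j+d)}+\dots,\qquad
2B(\zeta_{j+2})+4(j+2)\,\zeta_2\cdot\zeta_{j+2}=\dots,
\]
where the dots stand for functions that are already known. Inserting the first identity into the second, we get a \emph{linear} second order equation for $\psi_j$. Its leading coefficient is a nonzero multiple of $|\zeta_0'|^2\ge1$. The corresponding Taylor coefficient of $\psi^*$ solves it on $(0,1]$, and so extends uniquely to a solution on $(0,R']$. This completes the induction.

Let $j$ be odd, and suppose that all the coefficients of odd index found before step $j$ vanish. Then the dotted terms vanish, and the equation for $\psi_j$ is homogeneous. If $\psi_j=0$ on $(0,1]$, it follows that $\psi_j\equiv0$ and $\zeta_{j+2}\equiv0$. By Proposition \ref{prop_core}(b), this applies to $j=1$, and to every odd $j$ if $k=3$. Furthermore, since the $\psi_i$ are real, \eqref{Ej} shows that each $\zeta_j$ takes values in $\R\mathbf e$ on any interval $J$ as in (d).

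\medskip
\noindent\textbf{Step 2:} \textsl{summation.}

By Borel's lemma, if $\delta_j\to0$ fast enough, the series
\[
\sum_j\zeta_j(r)\,s^j\,\eta(s/\delta_j),\qquad\sum_j\psi_j(r)\,s^j\,\eta(s/\delta_j)
\]
define smooth functions on $[\frac12,R']\times\R$ with the prescribed Taylor series. For small $|s|$, we interpolate by a cut-off function of $r$ between $(\zeta^*,\psi^*)$, for $r\le\frac23$, and these sums, for $r\ge1$. This does not alter the Taylor series. The resulting functions $(\tilde\zeta,\psi)$ solve \eqref{E} and \eqref{C} up to errors that are flat on $\{s=0\}$ and vanish for $r\le\frac23$. They are even in $s$ if $k=3$, and $\tilde\zeta\in\R\mathbf e$ for $r\in J$.

\medskip
\noindent\textbf{Step 3:} \textsl{restoring the constraint.}

We keep $\psi$ and look for $\zeta=\tilde\zeta+h\,\zeta_0'$, with $h(r,s)$ real, solving \eqref{C} exactly. This is a first order equation for $h$. At $s=h=h_r=h_s=0$ it is satisfied, its derivative with respect to $h_r$ is $2|\zeta_0'|^2>0$, and its derivative with respect to $h_s$ is zero. By the implicit function theorem, near these values it is equivalent to
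\[
h_r=G(r,s,h,h_s).
\]
Here $G=G(r,s,h,q)$ is smooth, $G_q(r,0,0,0)=0$, and $G(r,s,0,0)$ is flat on $\{s=0\}$ and vanishes for $r\le\frac23$. Consider the characteristic system
\[
\frac{ds}{dr}=-G_q,\qquad\frac{dh}{dr}=G-qG_q,\qquad\frac{dq}{dr}=G_s+qG_h,
\]
with $(s,h,q)=(\sigma,0,0)$ at $r=\frac12$. For $\sigma=0$ the solution is zero. For small $\sigma$, it therefore exists on $[\frac12,R']$ and is $O(|\sigma|)$. Since $|G|+|G_s|\le C(|h|+|q|)+C_j|s|^j$, Gronwall's lemma gives $|h|+|q|\le C_j|\sigma|^j$ for every $j$. In particular, $X=\partial_\sigma s|_{\sigma=0}$ solves $X'=-G_{qs}X$ with $X(\frac12)=1$, and so never vanishes.

The characteristics thus foliate a neighborhood of $[\frac12,R']\times\{0\}$ and define there a smooth solution $h$. It is flat on $\{s=0\}$ and vanishes for $r\le\frac23$. If $k=3$, then $G(r,-s,h,-q)=G(r,s,h,q)$, so $h$ is even in $s$.

For $\eps_0$ small, (a), (b) and (d) follow. For $r\ge\frac12$, the left-hand side of \eqref{E} is still flat on $\{s=0\}$, and it remains smooth and flat after multiplication by $\lambda$. A smooth function of $(r,s)$ that is flat on $\{s=0\}$ is a smooth function of $(r,z)$. For $r\le\frac23$ we have $\diver(\lambda Du)=0$. This proves (c).
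\end{proof}

\subsection{Cutting off with a smooth force}

Let $(\zeta,\lambda)$ be as in Proposition \ref{prop_ext}, and fix $0<\eps<\min\{\eps_0,1,T/8\}$. In case (EP) the solution is not $C^2$ across the free boundary $\Gamma$, so multiplying it by a cut-off function would make the force discontinuous. We first bring the free boundary to an end.

\begin{lemma}\label{lem_off}
In case {\rm(EP)}, there is a compatible pair $(\hat\zeta,\hat\lambda)$ on $\{r\le R',\ s<\eps\}$ such that
\begin{itemize}
\item[\rm(a)] $(\hat\zeta,\hat\lambda)=(\zeta,\lambda)$ for $s\le\eps/8$, and $\hat\zeta=\zeta$ for $r\ge\frac12$;
\item[\rm(b)] for $s\ge\eps/2$, the map $\hat u$ is smooth and $\hat\lambda=1$;
\item[\rm(c)] for $s>0$, both $\hat\lambda$ and $D\hat u$ are continuous, and $\diver(\hat\lambda D\hat u)$ is smooth.
\end{itemize}
\end{lemma}

\begin{proof}
Near $\Gamma$, let $\zeta^e$ and $\zeta^p$ be the analytic extensions of $\zeta^*$ from $\{t\ge T\}$ and from $\{t\le T\}$, respectively. Let $1+\mu$ be the extension of $\lambda^*$ from $\{t\le T\}$. These functions are real, $\cD\zeta^e=0$ and $H[\zeta^p]=L^2$.

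By \eqref{eq_Hw}, the vector field $\nabla\zeta^p$ is transversal to $\Gamma$ and points into $\{t<T\}$. We assign coordinates $(\rho,\tau)$ to the point reached by its flow at time $\rho$, starting from the point of $\Gamma$ with $s=\tau$. Then $\partial_\rho=\nabla\zeta^p\cdot\nabla$. For small $\delta>0$, the rectangle
\[
\mathcal R\doteq\{|\rho|\le\delta,\ \eps/6\le\tau\le2\eps\}
\]
lies in the set where $0<r<\frac12$ and $|s-\tau|<\eps/24$. Constants below may depend on $\eps$, but not on $\delta$.

The function $h\doteq\zeta^e-\zeta^p$ vanishes on $\Gamma$ together with its gradient. By \eqref{reduced},
\[
\mathcal T\mu=\cD h,\qquad\text{where }\ \mathcal T\mu\doteq\partial_\rho\mu+\mu\,\cD\zeta^p .
\]
On $\Gamma$ we have $\mu=0$ and $\partial_\rho\mu>0$, by Proposition \ref{prop_core}(c). Hence $|\nabla\rho|^2\partial_\rho^2h=\cD h>0$ there. For $\delta$ small, we deduce that on $\mathcal R$
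\begin{equation}\label{signs}
0\le h\le C\rho^2,\qquad\partial_\rho h\le-C^{-1}|\rho|\ \text{ if }\rho\le0,\qquad\mu\ge C^{-1}\rho\ \text{ if }\rho\ge0 .
\end{equation}
Write $\sigma=\eps/4-\tau$. Choose a smooth function $\chi(\tau)$ with values in $[0,1]$, equal to $1$ for $\tau\le\eps/5$, positive exactly for $\sigma>0$, and equal to $e^{-1/\sigma}$ for small $\sigma>0$. Then $|\chi'|+|\chi''|\le C\sigma^{-4}\chi$ for $\sigma>0$.

\medskip
\noindent\textbf{Step 1:} \textsl{the side $t\ge T$.}

Here we take $\hat\lambda=1$. Let $\theta\doteq1-(1-\chi(\tau))\,\eta(\rho/\delta)$. We set $\hat\zeta=\zeta^p+\theta h$ on $\mathcal R\cap\{\rho\le0\}$, and $\hat\zeta=\zeta$ elsewhere. As a function of $(\rho,\tau)\in\R^2$, $\theta$ is non-negative with second derivatives bounded by $C\delta^{-2}$. By Taylor's formula, $|\nabla\theta|^2\le C\delta^{-2}\theta$. Moreover, $\partial_\rho\theta\le0$ for $\rho\le0$. Using \eqref{signs}, on $\mathcal R\cap\{\rho\le0\}$ we get
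\begin{align*}
H[\hat\zeta]-L^2&=2\theta\,\partial_\rho h+2h\,\partial_\rho\theta+|\theta\nabla h+h\nabla\theta|^2+\frac{k^2}{r^2}\,\theta h\,(2\zeta^p+\theta h)\\
&\le-C^{-1}\theta|\rho|+C\theta\rho^2 .
\end{align*}
This is non-positive for $\delta$ small, so the pair is compatible on this side.

\medskip
\noindent\textbf{Step 2:} \textsl{the side $t\le T$.}

We can write $\cD(\chi h)=\chi\,\cD h+\chi'b_1+\chi''b_2$, where $b_1,b_2$ are smooth and vanish on $\Gamma$. Solve the linear ordinary differential equations $\mathcal T\mu_i=b_i$ with $\mu_i=0$ on $\Gamma$. Then $\mu_i=O(\rho^2)$. Since $\chi$ does not depend on $\rho$, the function $E\doteq\chi'\mu_1+\chi''\mu_2$ satisfies
\[
\mathcal T(\chi\mu+E)=\cD(\chi h).
\]
To preserve positivity, replace $E$ by
\[
\tilde E\doteq E\,\eta\Big(\frac\rho{\delta\sigma^4}\Big)\ \text{ for }\sigma>0,\qquad\tilde E\doteq0\ \text{ for }\sigma\le0 .
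\]
Because $\chi$ is flat at $\sigma=0$, the function $\tilde E$ is smooth, with support in the interior of $\mathcal R$. The difference $E-\tilde E$ vanishes near each point of $\Gamma$ with $\sigma\ne0$. By continuity it is flat on $\Gamma$. For $\rho\ge0$ and $\delta$ small, we have $|\tilde E|\le C\delta\chi\rho\le\chi\mu$.

Extend $\chi(\tau)$ from $\mathcal R$ to a smooth function $\hat\chi(r,s)$ with values in $[0,1]$, equal to $1$ for $s\le\eps/8$ and to $0$ for $s\ge\eps/2$. On $\{t\le T\}$ we set
\[
\hat\lambda\doteq1+\hat\chi\,(\lambda-1)+\tilde E\ \ge1 .
\]
On this side $H[\hat\zeta]=H[\zeta]=L^2$, so the pair is compatible.

\medskip
\noindent\textbf{Step 3:} \textsl{conclusion.}

Both $\hat\lambda$ and $\nabla\hat\zeta$ are continuous across $\Gamma$. Near $\Gamma$,
\[
\hat\lambda\,\cD\hat\zeta+\nabla\hat\lambda\cdot\nabla\hat\zeta=
\begin{cases}
\cD(\zeta^p+\chi h)&\text{if }\rho<0,\\
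\cD(\zeta^p+\chi h)-\mathcal T(E-\tilde E)&\text{if }\rho>0 .
\end{cases}
\]
The two expressions differ by a function that is flat on $\Gamma$, which proves (c). Where $\chi=0$ we have $\hat\zeta=\zeta^p$ on both sides of $\Gamma$ near $\Gamma$, which gives (b). Property (a) is clear.
\end{proof}

In case (BI) we simply put $(\hat\zeta,\hat\lambda)=(\zeta,\lambda)$. Choose smooth functions $\beta,\gamma$ on $[0,\infty)$ and a number $s_0>\eps$ such that
\begin{itemize}
\item[-] $\beta(s)=s$ on $[0,2\eps/3]$, $\ 0\le\beta'\le1$, and $\beta$ is constant on $[\eps,\infty)$;
\item[-] $\gamma=0$ on $[0,\eps]$, $\ \gamma=\pi/2$ on $[s_0,\infty)$, and $\|\gamma'\|_\infty\sup|\hat\zeta|<L$.
\end{itemize}
Notice that $\beta<\eps$, and that $\|\gamma'\|_\infty$ can be made as small as we wish by increasing $s_0$.

\begin{proposition}\label{prop_cut}
On the cylinder $\mathcal C\doteq\{r\le R'\}\subset\R^n$, define
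\begin{equation}\label{def_u}
u\doteq L^{-1}\cos\gamma(s)\;\hat\zeta\big(r,\beta(s)\big)\,e^{ik\omega}.
\end{equation}
Then $u=u^*$ near the origin and $u=0$ for $s\ge s_0$. Moreover, there is $f\in C^\infty(\mathcal C;\R^2)$, vanishing near the origin, such that on each bounded domain $\Omega\subset\mathcal C$ the map $u$ weakly solves \eqref{EL} and minimizes $I_f$ in $\mathcal K_u$.
\end{proposition}

\begin{proof}
For $s\le\eps$, the inequality $|\beta'|\le1$ gives $L^2|Du|^2\le H[\hat\zeta](r,\beta(s))$. For $s\ge\eps$,
\[
L^2|Du|^2\le\cos^2\gamma\;H[\hat\zeta]\big(r,\beta(\eps)\big)+\sin^2\gamma\;(\gamma')^2\sup|\hat\zeta|^2 .
\]
Hence $|Du|\le1$, and in case (BI) the inequality is strict for $s>0$. The map $u$ is smooth for $s>\eps/2$. There we take the multiplier $(1-|Du|^2)^{-1/2}$ in case (BI), and $1$ in case (EP). For $s<2\eps/3$ we take $\hat\lambda$. The two definitions agree on the overlap, and yield a compatible pair $(u,\bar\lambda)$.

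By Proposition \ref{prop_ext} and Lemma \ref{lem_off}, the map $f\doteq-\diver(\bar\lambda Du)$ is smooth for $s>0$, extends smoothly across $\Pi$, and vanishes near the origin. The bounds \eqref{bounds} hold on bounded sets. For $r\ge\frac12$ they follow from Proposition \ref{prop_ext}(b). For $r\le\frac12$ they follow from
\begin{equation}\label{corebounds}
\lambda^*\le C(1+t^{-\alpha}),\qquad\lambda^*|D_zu^*|\le C,
\end{equation}
which are consequences of Proposition \ref{prop_core}. We conclude by Lemma \ref{lem_min}.
\end{proof}

\section{Proofs of the main theorems}\label{sec_proofs}

\subsection{Proof of Theorem \ref{teo_entire}}

Take the pair in Proposition \ref{prop_core}. By \eqref{corebounds} and Lemma \ref{lem_min}, it is a weak solution on $\R^n$. The formula for $u^*$ on $\Pi$ follows from $v(0)=1$. A map that is positively homogeneous of degree one and differentiable at the origin is linear. Since $y^k/|y|^{k-1}$ is not linear, $u^*$ is not differentiable at the origin. \qed

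\subsection{Proof of Theorem \ref{teo_six}}

Take $k=2$, so that $d=n-5\ge1$. The solution of \eqref{riccati} exists on $(0,R']$ for some $R'>1$. We claim that
\begin{equation}\label{slack}
|\zeta_0(R)|<R\qquad\text{for some }R\in(1,R').
\end{equation}
Otherwise $|\zeta_0|=r$ on $(0,R')$. This forces $\ell(r)=r$ and $|\mathbf c(\ell)|=\ell$ there, so $\mathbf c$ is straight on $[0,R']$, contrary to our choice.

Let $u$ and $f$ be given by Proposition \ref{prop_cut}, with $\eps$ and $\gamma$ to be specified. Choose a smooth convex function $\Theta:[0,\infty)\to[0,\infty)$ vanishing exactly on $[0,s_0]$. The domain
\[
\Omega\doteq\big\{r^2/R^2+\Theta(s)<1\big\}
\]
is smooth, bounded and convex. At each of its boundary points, either $r=R$ or $s>s_0$. It only remains to find a strictly admissible $g$ with $g=u$ on $\partial\Omega$.

For $\kappa>0$, let $\Phi(y)\doteq y^2/\sqrt{|y|^2+\kappa^2}$. Setting $X=r^2/(r^2+\kappa^2)\in[0,1)$, we compute
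\[
|D\Phi|^2=X(2-X)^2+4X\le5=L^2,
\]
since this polynomial is increasing and equals $5$ at $X=1$. Define
\[
g\doteq L^{-1}\cos\gamma(s)\;\zeta\big(R,\beta(s)\big)\;\frac{\sqrt{R^2+\kappa^2}}{R^2}\,\Phi(y).
\]
By \eqref{def_u}, $g=u$ for $r=R$, and both maps vanish for $s\ge s_0$. Hence $g=u$ on $\partial\Omega$. Since $\partial_s\zeta=\partial_s^3\zeta=0$ at $s=0$, we have $g\in C^4(\overline\Omega;\R^2)$. On $\Omega$,
\[
|D_yg|\le\frac{\sqrt{R^2+\kappa^2}}{R^2}\sup_{s<\eps}|\zeta(R,s)|,\qquad
|D_zg|\le\sup_{s<\eps}|\zeta_s(R,s)|+\|\gamma'\|_\infty\sup_{s<\eps}|\zeta(R,s)| .
\]
The function $\zeta$ does not depend on $\kappa$, $\eps$ or $\gamma$. As $\kappa$, $\eps$ and $\|\gamma'\|_\infty$ tend to zero, the first bound tends to $|\zeta_0(R)|/R$ and the second one to zero. By \eqref{slack}, we can choose these parameters so that $\|Dg\|_\infty<1$.

By Proposition \ref{prop_cut}, $u$ is the minimizer of $I_f$ in $\mathcal K_g$. It coincides with $u^*$ near the origin, so it is not differentiable there. \qed

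\subsection{Proof of Theorem \ref{teo_zero}}

Take $k=3$, so that $d=n-10$. Define $R>1$ by $\ell(R)=\ell_*$, and let $R'=R+1$. Neither $R'$ nor $\zeta_0$ depends on $n$, which enters \eqref{riccati} only through the factor $1/d$. If this factor is replaced by zero, the equation is linear and its solution exists on $[1,R']$. By continuous dependence on parameters, there is $n_0\ge11$ such that the solution of \eqref{riccati} exists on $(0,R']$ for each $n\ge n_0$. We fix such an $n$ and apply Proposition \ref{prop_ext}.

On an interval $J$ around $R$ we have $\zeta_0=(\ell_*-\ell(r))\,\mathbf e$. By Proposition \ref{prop_ext}(b) and (d), for $r\in J$ we can write $\zeta=\phi\,\mathbf e$, with $\phi$ real, smooth and even in $s$. Moreover, $\phi(R,0)=0$ and $\phi_r(R,0)=-L$. The implicit function theorem gives a smooth even function $a(s)$, defined for small $|s|$, such that
\[
a(0)=R,\qquad\zeta\big(a(s),s\big)=0 .
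\]
Choose $\eps$ so small that $a$ is defined on $[-\eps,\eps]$ with values in $J$. Let $u$ and $f$ be given by Proposition \ref{prop_cut}, take $\Theta$ as in the previous proof, and set
\[
\Omega\doteq\Big\{\frac{r^2}{a(\beta(s))^2}+\Theta(s)<1\Big\}\subset\mathcal C .
\]
Since $a$ is even, $z\mapsto a(\beta(|z|))$ is smooth on $\R^m$. The diffeomorphism $(y,z)\mapsto\big(y/a(\beta(|z|)),z\big)$ of $\R^n$ maps $\Omega$ onto a smooth bounded convex domain. Hence $\Omega$ is smooth and diffeomorphic to a ball.

At each point of $\partial\Omega$, either $r=a(\beta(s))$ or $s>s_0$. In both cases $u=0$, by \eqref{def_u}. By Proposition \ref{prop_cut}, $u$ is therefore the minimizer of $I_f$ with zero boundary values. It coincides with $u^*$ near the origin, and the proof is complete. \qed

\end{document}
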